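\documentclass[leqno,11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\ML}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\MN}{\mathcal{N}}
\newcommand{\MR}{\mathcal{R}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Ru}{\operatorname{Ru}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{A two-term Weyl law for elementary PFH spectral invariants}
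\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Edtmair's elementary spectral invariants of area-preserving surface diffeomorphisms satisfy a Weyl law whose error is known to be bounded. We identify the second term. In every rational Hamiltonian isotopy class, on a closed surface of any genus, it is given by the Ruelle invariant as soon as the periodic points have measure zero. Without this assumption, we bound the deviation by half the integral of the reciprocal period, and the constant one half is optimal. The same law follows for PFH spectral invariants. We also answer a question of Cristofaro-Gardiner--Humili\`ere--Mak--Seyfaddini--Smith on link spectral invariants.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and background}

In \cite{Edt22}, Edtmair defined spectral invariants $c_d$ of area-preserving surface diffeomorphisms by a max-min of areas of pseudo-holomorphic curves, following Hutchings' alternative to ECH capacities \cite{Hut22a}. Their central property is a Weyl law \cite[Theorem 1.6]{Edt22}: to leading order, $c_d$ is proportional to $d$ times a volume. It parallels the Weyl laws for periodic Floer homology (PFH) \cite{CPZ21,EH21} and for link spectral invariants \cite{CHMSS21}.

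This paper is about the next term. Hutchings \cite{Hut22b} conjectured that, for the ECH capacities of a generic star-shaped domain, this term is $-\frac12$ times the Ruelle invariant \cite{Rue85}, the average rotation of the linearized flow. He verified this for strictly convex and strictly concave toric domains; see \cite{Bei26} for a recent discussion. Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CHMSS22} proved the corresponding formula for the link spectral invariants of autonomous Hamiltonians on the disk with finitely many critical values. They asked whether it holds for all Hamiltonians.

These results concern integrable systems. For general dynamics, the strongest result we know of is due to Edtmair \cite{Edt25}, who showed that the error terms in all of these Weyl laws, including the one for $c_d$, are $O(1)$. Here we determine the second term for surface diffeomorphisms without any integrability assumption.

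\subsection{Spectral invariants and the Ruelle invariant}

We keep the conventions of \cite{Edt22}. Let $(\Sigma,\omega)$ be a closed connected surface of genus $g$ and area $A$, and let $\phi$ be an area-preserving diffeomorphism. The mapping torus $Y_\phi=[0,1]\times\Sigma/(1,x)\sim(0,\phi(x))$ carries a closed $2$-form $\omega_\phi$ induced by $\omega$, and $\BR\times Y_\phi$ carries the symplectic form $ds\wedge dt+\omega_\phi$. One calls $\phi$ {\it rational} if the class $[\omega_\phi]/A$ is rational.

A Hamiltonian $H\in C^\infty(Y_\phi)$ defines the vector field $R_H=\partial_t+X_H$, where $\iota_{X_{H_t}}\omega=dH_t$. It spans the kernel of $\omega_\phi+dH\wedge dt$, preserves $dt\wedge\omega_\phi$, and has return map $\phi_H=\phi\circ\phi_H^1$. For non-degenerate $H_+>H_-$, set
\[
c_{d,k}(H_+,H_-)\coloneqq\sup_{J,\,x_1,\dots,x_k}\ \inf_u\ \mathcal E(u).
\]
Here $J$ is a compatible almost complex structure on $\BR\times Y_\phi$ which is adapted to $H_\pm$ near $s=\pm\infty$. The $J$-holomorphic curve $u$ has degree $d$ over the $(s,t)$-cylinder, passes through the points $x_i$, and is asymptotic to periodic orbits. Its energy $\mathcal E(u)$ is its area between the graphs of $H_\pm$, plus the integrals of $\omega_\phi+dH_\pm\wedge dt$ over the parts above and below. The definition extends to all pairs of Hamiltonians by shifting and continuity. For positive $d\geq g$ we write
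\[
D\coloneqq d-g+1,\qquad c_d\coloneqq\sup_{k\geq0}\,(c_{d,kD}-kA),\qquad \Vol(H_+,H_-)\coloneqq\int_{Y_\phi}(H_+-H_-)\,dt\wedge\omega_\phi .
\]
If $\phi$ is rational, then $c_d$ is finite for infinitely many $d$, and if $\phi$ is Hamiltonian, for all $d$ \cite[Corollary 1.17 and Theorem 1.10]{Edt22}. Edtmair's Weyl law says that $c_d/d\to\Vol/A$ along such $d$.

Consider the circle bundle of rays in the vertical tangent bundle of $Y_\phi$. An {\it angular form} is a $1$-form $\vartheta$ on this bundle which has integral $1$ over each circle and satisfies $d\vartheta=-\kappa$ for a $2$-form $\kappa$ on the base. Every Hermitian connection provides one. Transport a ray at $y$ by the linearized flow of $R_H$ for time $T$, integrate $\vartheta$ along this path, and divide by $T$. For almost every $y$ the result converges as $T\to\infty$ to a number $\rot_H(y)$ which does not depend on the ray \cite{Rue85}.

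\begin{definition}
The {\it relative Ruelle invariant} is
\[
\Ru(H_+,H_-)\coloneqq\int_{Y_\phi}(\rot_{H_+}-\rot_{H_-})\,dt\wedge\omega_\phi+\int_{Y_\phi}(H_+-H_-)\,dt\wedge\kappa .
\]
\end{definition}

It is independent of $\vartheta$ (Lemma \ref{lem:ruelle}). If $\phi=\id$ and $H$ is supported in a disk, then $\Ru(H,0)$ is the classical Ruelle invariant of $\phi_H^1$.

\subsection{Two-term Weyl law}

For an area-preserving diffeomorphism $f$, let $\operatorname{per}_f(x)\in\{1,2,\dots,\infty\}$ be the minimal period of $x$, and put
\[
\Pi(f)\coloneqq\int_\Sigma\frac{\omega}{\operatorname{per}_f}\in[0,A].
\]

\begin{theorem}[Two-term Weyl law]\label{thm:main}
Let $\phi$ be rational, and let $d$ tend to infinity through values for which $c_d$ is finite. Then for all $H_\pm\in C^\infty(Y_\phi)$,
\[
\limsup_{d}\left|c_d(H_+,H_-)-\frac{d-g+1}{A}\Vol(H_+,H_-)+\frac12\Ru(H_+,H_-)\right|\leq\frac{\Pi(\phi_{H_+})+\Pi(\phi_{H_-})}{2}.
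\]
In particular, if the periodic points of $\phi_{H_+}$ and of $\phi_{H_-}$ have measure zero, then
\begin{equation}\label{eq:twoterm}
c_d(H_+,H_-)=\frac{d-g+1}{A}\Vol(H_+,H_-)-\frac12\Ru(H_+,H_-)+o(1).
\end{equation}
\end{theorem}

A non-degenerate Hamiltonian has countably many periodic orbits, so \eqref{eq:twoterm} holds for $C^\infty$ generic pairs. The measure zero condition is the analogue of the hypothesis in the two-term Weyl law for the Laplacian \cite{DG75}. Since $\Pi(\id)=A$, the next result shows that it cannot be dropped, and that the factor $\frac12$ in front of $\Pi$ is optimal in every genus.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $\phi=\id$ and suppose that the periodic points of $\phi_H^1$ have measure zero. Then
\[
c_d(H,0)=\frac{d-g+1}{A}\Vol(H,0)-\frac12\Ru(H,0)-\frac A2+o(1).
\]
\end{theorem}

\begin{remark}
The Weyl laws for $c_d$ in \cite{Edt22,Edt25} assume only finiteness, whereas our proof uses rationality. We know of no irrational $\phi$ for which infinitely many $c_d$ are finite. The proof also uses the fibration of $Y_\phi$ over the circle, and it does not settle Hutchings' conjecture for ECH capacities.
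\end{remark}

\subsection{Relationship with PFH and link spectral invariants}

Let $\gamma\subset Y_\phi$ be a reference cycle of degree $d$ and let $\sigma\in HP(\phi,\gamma)$ be a non-zero PFH class, in the notation of \cite{EH21} and \cite[\S1.5]{Edt22}. Put
\[
\Delta_\sigma(H_+,H_-)\coloneqq c_\sigma(\phi,\gamma,H_+)-c_\sigma(\phi,\gamma,H_-)+\int_\gamma(H_+-H_-)\,dt .
\]
The class $\sigma$ is {\it $U$-cyclic of order $m$} if $U^{mD}\sigma=q^{-m[\Sigma]}\sigma$, where $q$ is the Novikov variable.

\begin{cor}\label{cor:pfh}
Let $\phi$ be rational and let $\sigma_i$ be $U$-cyclic classes of a common order, with degrees $d_i\to\infty$. Then Theorem \ref{thm:main} holds with $\Delta_{\sigma_i}$ in place of $c_{d_i}$.
\end{cor}

By \cite{CPPZ21}, with mod $2$ coefficients all non-zero classes over monotone reference cycles of large degree are $U$-cyclic, of an order depending only on $b_1(Y_\phi)$. So Corollary \ref{cor:pfh} refines \cite[Theorem E]{Edt25}.

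After homogenization the periodic points no longer matter. Let $\mu_d$ be the homogenized spectral invariant of a monotone link with $d$ components on the sphere of area $1$ \cite{CHMSS21}.

\begin{cor}\label{cor:link}
For every $H\in C^\infty(\BR/\BZ\times S^2)$,
\[
\lim_{d\to\infty}d\,\big(\mu_d(H)-\Vol(H,0)\big)=\Vol(H,0)-\tfrac12\Ru(H,0).
\]
\end{cor}

If $H$ is supported in a hemisphere, then $\Vol(H,0)$ is the Calabi invariant, and we obtain an affirmative answer to \cite[Question 1.5]{CHMSS22}.

\subsection{Strategy of the proof}

As in \cite{Edt22}, it suffices to bound $c_d$ from below. We deform $H_\pm$ until almost all of the mapping torus consists of rigid tubes around long periodic orbits. These orbits bound a symplectic surface $S$, and the cobordism behaves like a disk bundle over $S$. The Riemann--Roch theorem on $S$ then gives both terms. This picture is modeled on the polarizations of Donaldson \cite{Don96} and Biran \cite{Bir01}, and the count is close to Wormleighton's algebraic capacities \cite{Wor22}.

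The deformation has to leave the second term almost unchanged. We ensure this by filling the region that it sweeps out with balls whose widths have a small sum. The idea of filling such regions by means of Banyaga's simplicity theorem is Edtmair's \cite{Edt25}. To make the sum small, we first remove the Lyapunov exponent by the perturbation of Ma\~n\'e and Bochi \cite{Boc02}, and then confine the deformation to the complement of a Rokhlin tower.

\medskip
\noindent{\bf Organization.} In \S\ref{sec:error} we relate error terms to ball packings. In \S\ref{sec:reduction} we reduce to maps with few periodic points and small Lyapunov exponent. The deformation is constructed in \S\ref{sec:polarizations}, and the Riemann--Roch estimate is proved in \S\ref{sec:lower}. The results stated above are deduced in \S\ref{sec:proofs}. The appendices treat the Ruelle invariant and a fragmentation lemma.

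\section{Error terms and ball packings}\label{sec:error}

From now on $\phi$ is rational. We write $|U|$ for the area of $U\subset\Sigma$. The open disk of area $u$ is $\BD(u)$, with coordinates $\rho=\pi|z|^2$ and $\theta\in\BR/\BZ$.

\subsection{Error terms}

We use the following properties from \cite[Theorems 1.3 and 1.6]{Edt22}. The function $c_{d,k}$ is $C^0$ continuous, and adding constants $C_\pm$ to $H_\pm$ adds $d(C_+-C_-)$ to it. It is superadditive:
\[
c_{d,k+k'}(H_1,H_3)\geq c_{d,k}(H_1,H_2)+c_{d,k'}(H_2,H_3).
\]
It is at least Hutchings' capacity $c_k^H$ of any disjoint union of balls embedded between the two graphs. Finally, if $c_d$ is finite, then
\begin{equation}\label{eq:antisym}
c_d(H_+,H_-)+c_d(H_-,H_+)\leq c_d(H_+,H_+)=0.
\end{equation}

Call two Hamiltonians {\it equivalent} if they are joined by a smooth path along which $\phi_H$ and $\int H\,dt\wedge\omega_\phi$ are constant. Along such a path a finite $c_{d,k}$ varies continuously in a fixed null set \cite[Theorem 1.3(5), Lemmas A.1 and A.2]{Edt22}, so it is constant. Define
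\[
e_{d,k}\coloneqq c_{d,k}-\frac{kA}{D}-\frac DA\Vol+\frac12\Ru .
\]
By Lemma \ref{lem:ruelle}, $e_{d,k}$ is superadditive, and it is unchanged if we add constants to the Hamiltonians or replace them by equivalent ones. The {\it loss}
\[
\ell(H,H')\coloneqq\inf\Big\{\ell\geq0\ \Big|\ \sup_k e_{d,k}(H,H')\geq-\ell\ \text{ for all }d\Big\}
\]
has the same invariance properties and satisfies $\ell(H_1,H_3)\leq\ell(H_1,H_2)+\ell(H_2,H_3)$.

For $f=\phi_H$ and $F\in C^\infty(Y_f)$, let $H\#F\coloneqq H+F\circ(\phi_H^t)^{-1}$. Its return map is $f\circ\phi_F^1$. The symplectomorphism
\[
\BR\times Y_f\to\BR\times Y_\phi,\qquad(s,t,x)\mapsto\big(s+H(t,\phi_H^t(x)),t,\phi_H^t(x)\big)
\]
takes the graphs of $0$ and $F$ to those of $H$ and $H\#F$. If $F$ is only given on $[0,1]\times\Sigma$ or on $\Sigma$, we first reparametrize time so that it vanishes near $t=0,1$.

\subsection{Ball packings}

\begin{definition}
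An open symplectic $4$-manifold of finite volume has {\it cost at most $c$} if all but arbitrarily little of its volume can be filled by finitely many disjoint closed balls whose widths add up to at most $c$.
\end{definition}

Cost is subadditive under cutting along null sets and scales linearly with the symplectic form.

\begin{lem}\label{lem:loss}
If $H\geq H'$ and the open region between the graphs has cost at most $c$, then $\ell(H,H')\leq\frac12\big(c+|\Ru(H,H')|\big)$.
\end{lem}

\begin{proof}
Consider disjoint balls of widths $a_i$ in the region. Put $x=D/A$, $j_i=\lfloor xa_i\rfloor$ and $k=\sum j_i(j_i+1)/2$. The ball and disjoint union formulas for $c_k^H$ in \cite{Hut22a} give $c_{d,k}(H,H')\geq\sum j_ia_i$. For $j=\lfloor y\rfloor$ we have $2jy-j(j+1)\geq y^2-y$. Hence
\[
c_{d,k}(H,H')-k/x\geq x\sum a_i^2/2-\sum a_i/2.
\]
Now let the volume $\sum a_i^2/2$ tend to $\Vol(H,H')$.
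\end{proof}

For a function $G\geq0$ on an open surface $U$, let $\langle G\rangle\coloneqq\{0<s<G(x)\}\subset\BR\times(0,1)\times U$. Fix once and for all a non-zero radial function $F_0\in C_c^\infty(\BD(1))$ with $0\leq F_0<1-\rho$.

\begin{lem}\label{lem:cost}
\begin{enumerate}
\item A product of connected open surfaces of areas $x$ and $y$ has cost at most $2(x+y)$.
\item If $F(\rho)$ is convex, non-increasing and compactly supported in $\BD(u)$, then $\langle F\rangle$ has cost at most $u+F(0)$.
\item The regions $\langle1\pm F_0\rangle$ over $\BD(1)$ have finite cost.
\end{enumerate}
\end{lem}

\begin{proof}
We use Traynor's trick \cite{Tra95}: a disk embeds in $(0,\infty)\times(0,1)$ with $s\leq\pi|z|^2+\epsilon$. Thus every compact subset of $\{\pi|z|^2<G(x)\}\subset\BC\times U$ embeds in $\langle G\rangle$. Likewise, the Lagrangian product of $(0,1)^2$ with a right triangle with legs $u$ contains balls of every width less than $u$.

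(1) Up to arbitrarily small area, each factor is a rectangle. Euclid's algorithm cuts an $x\times y$ rectangle into squares whose sides add up to at most $x+y$, and each square into two triangles.

(2) Approximate $F$ from below by a convex piecewise linear function with rational slopes. We get a concave toric domain with intercepts $x\leq u$ and $y\leq F(0)$, which is filled by the balls of its weight expansion \cite{CCFHR14}. Removing the first triangle, of size $w$, leaves two concave regions whose four intercepts add up to at most $x+y-w$. By induction the weights add up to at most $x+y$ (cf.\ \cite{Hut22b}).

(3) Cut along $s=\rho$. The lower part is a triangle times a square, up to a null set. The symplectomorphism $(s,t,\rho,\theta)\mapsto(s-\rho,t,\rho,\theta+t)$ takes the upper part to $\langle1-\rho\pm F_0\rangle$. The domain $\{\pi|z|^2\leq1-\rho\pm F_0\}\subset\BC^2$ is compact and connected with smooth boundary. By \cite[Theorem A]{Edt25}, any such domain can be filled up to arbitrarily small volume by a fixed number of equal balls.
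\end{proof}

A {\it convex bump} is a function $F=\sum F_i(\rho)$ supported in finitely many disjoint closed Darboux disks $U_i\subset\Sigma$, with each $F_i$ as in Lemma \ref{lem:cost}(2). For both pairs $(H_1,H_2)=(H,H\#(-F))$ and $(H\#F,H)$, the two lemmas give
\begin{equation}\label{eq:bump}
2\,\ell(H_1,H_2)\leq\sum_i\big(|U_i|+F_i(0)\big)+|\Ru(H_1,H_2)| .
\end{equation}

\section{Periodic points and Lyapunov exponents}\label{sec:reduction}

All metrics on $\Sigma$ will have area form $\omega$, so that $Df$ and its inverse have the same norm. The numbers
\[
\Lambda(f)\coloneqq\lim_{N\to\infty}\frac1N\int_\Sigma\log\|Df^N\|\,\omega,\qquad\Lambda_\infty(f)\coloneqq\lim_{N\to\infty}\frac1N\max_\Sigma\log\|Df^N\|
\]
do not depend on the metric. The goal of this section is the following result.

\begin{prop}\label{prop:reduction}
For every $H$ there is $K$ with the following property. For every $\delta>0$ there are Hamiltonians $H'$ and $H''$ with
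\[
\ell(H,H'),\ \ell(H'',H)\leq\tfrac12\Pi(\phi_H)+\delta
\]
whose return maps satisfy $\Pi<\delta$, $\Lambda<\delta$ and $\Lambda_\infty<K$.
\end{prop}

We use Rokhlin's lemma in this form: for all $n$ and $\epsilon>0$ there is an open set $E$ such that $E,f(E),\dots,f^{n-1}(E)$ are disjoint and miss area at most $n\Pi(f)+\epsilon$. Indeed, the usual lemma handles the aperiodic points, and on an orbit of period $p$ one needs to miss at most the fraction $n/p$. Then pass to a compact subset of the base and to a small neighborhood of that subset.

\begin{lem}\label{lem:periodic}
For every $f$ and $\delta>0$ there is a convex bump $F$ with $\sum|U_i|\leq\Pi(f)+\delta$ such that $f_\tau\coloneqq f\circ\phi_F^\tau$ satisfies $\Pi(f_\tau)<\delta$ for all small $\tau\neq0$.
\end{lem}

\begin{proof}
Fix $n>3A/\delta$ and let $\mathcal P$ be the set of points of period at most $n$. Almost every point of period $p$ is a density point of the fixed point set of $f^p$, and so satisfies $Df^p=\id$.

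A Borel set meeting each orbit in $\mathcal P$ once has area at most $\Pi(f)$. Approximate it from inside by a compact set $E$ on which the period is locally constant. The remaining points on the orbits through $E$ form a compact set $E'$ disjoint from $E$. Cover nearly all of $E$ by disjoint closed disks which avoid $E'$ and have total area at most $\Pi(f)+\delta$. Choose a convex bump $F$ with $dF\neq0$ on nearly all of these disks. We can thus arrange that every $x\in\mathcal P$ outside a set of area $\delta/3$ has the following properties: $Df^p(x)=\id$, and its orbit meets the disks in a single point, at which $dF\neq0$.

For such $x$ we have $\partial_\tau f_\tau^{jp}(x)=j\,\partial_\tau f_\tau^p(x)\neq0$ at $\tau=0$, for all $j\geq1$. So the period of $x$ under $f_\tau$ exceeds $n$ for small $\tau\neq0$. The same holds for every $x\notin\mathcal P$. By dominated convergence, $\limsup_{\tau\to0}\Pi(f_\tau)\leq\delta/3+A/n$.
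\end{proof}

\begin{lem}\label{lem:bochi}
Given a metric, $K_0$ and $\delta>0$, there is $\delta'>0$ with the following property. Suppose that $\|Df\|\leq K_0$ and $\Pi(f)<\delta'$. Then for either sign there is a convex bump $F$ with $|F_i'|\leq1$ and $\sum|U_i|<\delta$ such that $f'=f\circ\phi_F^{\pm1}$ satisfies
\[
\Pi(f')<\delta,\qquad\Lambda(f')<\delta,\qquad\Lambda_\infty(f')<\log K_0+1.
\]
\end{lem}

\begin{proof}
Fix a small $\epsilon>0$ and a convex profile on $\BD(1)$ which has slope $-1$ on $[0,1-\epsilon]$ and vanishes near $1$. Let $C_\epsilon\geq1$ bound the derivative of its flow for times in $[-1,1]$, after rescaling into any nearly isometric Darboux disk. Next fix a large $n$ and take $\delta'<\epsilon/n$. Let $E$ be the open base of a tower of height $n$ which misses area at most $2\epsilon$.

For $x\in E$ and $0\leq m\leq n$ put $A_1=Df^m(x)$ and $A_2=Df^{n-m}(f^m(x))$. The ratio $\|A_1\|/\|A_2\|$ is at most $1$ for $m=0$, is at least $1$ for $m=n$, and changes by a factor at most $K_0^2$ at each step. So it lies in $[K_0^{-2},1]$ for some $m<n$. Let $R$ be a rotation taking the major axis of the image of the unit circle under $A_1$ to the direction most contracted by $A_2$. Then $\|A_2RA_1\|\leq K_0^2$.

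On a small nearly round disk $U$ around $f^m(x)$, multiply the rescaled profile by a number in $[0,1]$ so that its time-$(\pm1)$ map is $R$ on the inner fraction $1-\epsilon$ of $U$. If $U$ is small enough, the perturbed $n$-th iterate has derivative at most $2K_0^2$ on the corresponding part of $f^{-m}(U)\subset E$. The sets $f^{-m}(U)$ have bounded eccentricity. By Vitali's theorem, finitely many disjoint ones cover $E$ up to area $\epsilon/n$. The corresponding disks are disjoint, have total area at most $A/n$, and define $F$.

An orbit of $f'$ meets these disks only while crossing the tower, and at most once per crossing. Hence $\Lambda_\infty(f')\leq\log K_0+n^{-1}\log C_\epsilon$. The crossings through the inner parts of the disks cover $\Sigma$ up to area $(3+A)\epsilon$. Splitting long orbit segments into such crossings and single steps gives
\[
\Lambda(f')\leq\frac An\log(2K_0^2)+(3+A)\,\epsilon\log K_0+\frac An\log C_\epsilon .
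\]
Periodic orbits of $f'$ meeting the disks contribute at most $A/n$ to $\Pi(f')$, and the others are orbits of $f$. So $\Pi(f')\leq\delta'+A/n$. Taking $\epsilon$ small and then $n$ large proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reduction}]
Let $K_0=2\max\|D\phi_H\|$ and $K=\log K_0+1$. Apply Lemma \ref{lem:periodic} and then Lemma \ref{lem:bochi}, subtracting both bumps to get $H'$ and adding both to get $H''$. By \eqref{eq:bump} and continuity of $\Ru$, the loss in the first step exceeds $\frac12\Pi(\phi_H)$ by as little as we like. By \eqref{eq:bump} and Lemma \ref{lem:ruelle}(4), the loss in the second step is at most $3\sum|U_i|$.
\end{proof}

\section{Polarizations}\label{sec:polarizations}

\subsection{Thin families}

Call a positive integer $M$ {\it admissible} if $[\omega_\phi]/a$ is an integral class, where $a\coloneqq A/M$. There are arbitrarily large admissible $M$. For each of them, fix a principal $\BR/\BZ$-bundle $\ML\to Y_\phi$ with a connection form $\alpha$ such that $a\,d\alpha=\omega_\phi$.

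\begin{definition}
A {\it polarization} of $H$ consists of a finite union $P$ of periodic orbits of $R_H$ and a section $\sigma$ of $\ML$ over $Y_\phi\setminus P$ with the following property. Each component of $P$ has a tubular neighborhood with coordinates $(t,\rho,\theta)$ in which
\[
\lambda\coloneqq a\,\sigma^*\alpha+H\,dt\quad\text{equals}\quad(\rho-a)\,d\theta .
\]
Its {\it defect} is $\sup|\lambda(R_H)|+|\MR|$, where
\[
\MR\coloneqq\int_{Y_\phi}\big(\rot_H\,dt\wedge\omega_\phi+\kappa\wedge\lambda\big)
\]
is computed with an angular form which is the standard one in these coordinates near $P$. A {\it thin family} is a smooth family $(H^r)_{r\geq0}$ of polarized Hamiltonians with a common link $P$, such that all data are independent of $r$ near $P$ and the defect tends to $0$ as $r\to\infty$.
\end{definition}

By Stokes' theorem, $P$ meets each fibre in $M$ points. The number $\MR$ does not depend on the angular form, by the computation in Lemma \ref{lem:ruelle}(1).

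\begin{prop}\label{prop:thin}
There is a constant $C$, depending only on $K$ and $A$, with the following property. Suppose that $f=\phi_H$ satisfies $\Pi(f)<n^{-2}$, $\Lambda(f)<n^{-2}$ and $\Lambda_\infty(f)<K$. Then for every sufficiently large admissible $M$ there is a thin family $(H^r)$ whose link has at most $C/(an)$ components and which satisfies
\[
\ell(H,H^r),\ \ell(H^r,H)\leq C/n\qquad\text{for all integers }r\geq1 .
\]
\end{prop}

For the rest of this section, $f$ and $n$ are as in the proposition, and $C$ denotes constants depending only on $K$ and $A$.

\subsection{A tower with bounded distortion}

\begin{lem}\label{lem:tower}
There are a metric on $\Sigma$ with $\log\|Df\|\leq K$ and finitely many area-preserving embeddings $\iota_i$ of closed Euclidean squares with the following properties. The maps $f^l\circ\iota_i$, $0\leq l\leq n$, have disjoint images and derivatives of norm at most $6$. The images with $l<n$ cover $\Sigma$ up to area $C/n$.
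\end{lem}

\begin{proof}
The construction of the metric follows an idea of Bochi and Navas \cite{BN11}. The inner products on $T_x\Sigma$ with area form $\omega$ form a hyperbolic plane, in which $\operatorname{dist}(j,h^*j)=\log\|Dh\|_j$ after normalization. If $j'$ is the pointwise midpoint of $j$ and $h^*j$, then non-positive curvature gives
\[
\operatorname{dist}(j',h^*j')\leq\tfrac12\operatorname{dist}\big(j,(h^2)^*j\big).
\]
Start with any metric $j_0$, let $N$ be a power of $2$, and apply this with $h=f^{N/2},f^{N/4},\dots,f$. We get a smooth metric with $\log\|Df\|\leq N^{-1}\log\|Df^N\|_{j_0}$ pointwise. For large $N$ it satisfies $\log\|Df\|\leq K$ and $\int\log\|Df\|\,\omega<n^{-2}$.

Take a tower of height $n+1$ with open base $E$ which misses area at most $3/n$. The points of $E$ with $\sum_{l<n}\log\|Df\|\circ f^l\geq1$ have area less than $n^{-2}$. Fill nearly all of the rest of $E$ by disjoint small Darboux squares with $\|D\iota_i\|\leq2$.
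\end{proof}

\subsection{Vortex sections}\label{subsec:vortex}

In this subsection we divide $\omega$, all Hamiltonians and the metric of Lemma \ref{lem:tower} by $a$. Then $\Sigma$ has area $M$ and converges locally to the Euclidean plane as $M\to\infty$. An object depending on $M$ is {\it bounded} if, for each $j$, its $C^j$ norms in normal coordinates on unit balls are at most a constant depending only on $K$ and $j$, once $M$ is large. How large $M$ must be may depend on all the data. The maps $f$, $f^l\circ\iota_i$ and their inverses are bounded, because their higher derivatives tend to zero.

We restrict $\ML$ to the fibre $\Sigma$ over $t=0$ and write the circle action additively. Parallel transport along $R_H$ for the connection $\alpha+H\,dt$ lifts $f$ to an automorphism of $(\ML,\alpha)$. In the same way, a Hamiltonian $F$ on $[0,1]\times\Sigma$ lifts $\phi_F^1$. These lifts are compatible with $\#$. Over an open set where $F$ is a constant, the lift is the translation by minus this constant.

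A {\it vortex section} over an open set $U\subset\Sigma$ consists of a finite set $P$ of poles, a section $\sigma$ of $\ML$ over $U\setminus P$, and disjoint Darboux charts $e_p:\BD(c)\to\Sigma$ centered at the poles in which $\sigma^*\alpha=(\rho-1)\,d\theta$. It is bounded if $1/c$, the charts, and the restriction of $\sigma^*\alpha$ to the complement of the disks $e_p(\BD(c/2))$ are bounded. Two vortex sections {\it agree} on an open set if their poles, sections and germs of charts agree there.

For fixed $L$ and large $M$, the surface has a geodesic triangulation with sides between $L$ and $3L$ and angles at least $\pi/7$, for example the Delaunay triangulation of a maximal $L$-separated set. We call it an $L$-triangulation.

\begin{lem}\label{lem:exist}
There is a bounded vortex section over $\Sigma$.
\end{lem}

\begin{proof}
Take a $10$-triangulation and choose $\sigma$ at the vertices. Extend it along each edge by parallel transport, corrected by at most one turn, and then to a neighborhood of the $1$-skeleton with $\sigma^*\alpha$ bounded. Over a triangle $\Delta$, radial parallel transport gives a smooth section with bounded connection form. Relative to it, $\sigma$ has winding number $-m$ along $\partial\Delta$, where $m=|\Delta|-\int_{\partial\Delta}\sigma^*\alpha$ is a bounded positive integer. So $\sigma$ extends over $\Delta$ with $m$ well separated poles of the required form.
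\end{proof}

The next lemma turns a bounded integer flow into a bounded motion of points. A similar step occurs in circle squaring \cite{MU17}.

\begin{lem}[Matching]\label{lem:matching}
Let $\sigma'$ and $\sigma$ be bounded vortex sections over $\Sigma$ and over $U$, which agree on $U\setminus E$ for a relatively closed set $E\subset U$. Then there are a bounded Hamiltonian $F$, with time-one map $\chi$, and a bounded function $b:\Sigma\to\BR$ such that:
\begin{enumerate}
\item $F$ and $b$ are supported within distance $C$ of $E$;
\item $b$ vanishes within distance $1/C$ of the poles of $\chi^*\sigma'$;
\item $\chi^*\sigma'-b$ agrees with $\sigma$ on $U$, except within distance $C$ of $\partial U$.
\end{enumerate}
\end{lem}

\begin{proof}
Take an $L$-triangulation. A unit ball contains a bounded number of poles. So after a perturbation which is bounded independently of $L$, the $1$-skeleton has distance at least $1/C$ from all poles. By Stokes' theorem, every triangle contains at least $L^2/10-CL$ poles of $\sigma'$.

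Consider the triangles whose unit neighborhoods lie in $U$, and the $\BR/\BZ$-valued function $\delta=\sigma'-\sigma$. At each of their vertices $v$, let $b(v)\in[0,1)$ be the lift of $\delta(v)$. For each of their edges $e$, from $v_0$ to $v_1$, put
\[
n_e\coloneqq\int_ed\delta-b(v_1)+b(v_0)\in\BZ .
\]
Then $|n_e|\leq CL$, and $n_e=0$ unless $e$ meets $E$. Fix $L$, depending only on $K$, so large that every triangle contains more than $3\max|n_e|$ poles of $\sigma'$. We now modify $\sigma'$ by Hamiltonian isotopies in three steps.

First, push a pole across $e$ by an isotopy supported in the interior of the union of the two adjacent triangles. This affects neither the vertices nor the other edges. The integer $n_e$ stays constant until the pole crosses $e$, and then jumps by $\pm1$ according to the direction. Using $|n_e|$ poles for each edge, we make all $n_e$ zero.

Now $\delta$ has winding number zero around each triangle, so the two sections have equally many poles in it. Second, match these poles by an isotopy supported inside the triangle, and then match their charts on smaller disks. For the latter, join the transition germ to its linear part by rescaling, join that to the identity, and cut off the generating Hamiltonian. Afterwards $\delta$ is constant near each pole. Since all $n_e$ vanish, $\delta$ has a smooth real lift $b$ with the chosen values at the vertices.

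Third, remove the constant value of $b$ near each pole by a radial Hamiltonian which is supported in its chart and is constant near the center.

Nothing is done in triangles where the two sections agree, and there $b=0$. Each operation takes place in a region of bounded size and involves a bounded number of uniformly separated poles. So it can be generated by a bounded Hamiltonian, keeping the poles uniformly separated. The operations can be grouped into a bounded number of rounds, with disjoint supports in each round. Hence $F$ is bounded. So is $b$, because $db$ and the values at the vertices are bounded. Finally, cut off $b$ near $\partial U$.
\end{proof}

A {\it twist} is a Hamiltonian $\pm|U|\,F_0\circ e^{-1}$, where $e$ embeds the closure of $\BD(1)$ onto a disk $U$ and multiplies areas by the constant $|U|$. A {\it layer} is a sum of twists with disjoint disks. The following lemma is proved in Appendix \ref{sec:fragmentation}.

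\begin{lem}[Fragmentation]\label{lem:fragmentation}
Let $F$ be a bounded Hamiltonian and let $O\subset\Sigma$ be the $(1/C)$-neighborhood of its support. Then $F$ can be deformed to a concatenation of a bounded number of layers, through Hamiltonians supported in $O$ with the same time-one map and the same integral. The disks of the layers lie in $O$ and have area at most $1$. Their number is at most a bounded multiple of $|O|$.
\end{lem}

\subsection{Construction of thin families}

\begin{proof}[Proof of Proposition \ref{prop:thin}]
{\bf Step 1:} {\it An almost invariant section.} We continue in rescaled units. Let $\lambda_0$ be a $\BZ^2$-periodic primitive of $dx\wedge dy$ on the complement of the centers of the unit grid squares, equal to $(\rho-1)\,d\theta$ near the centers. By averaging, we make it change sign under the reflections in the grid lines. Then its pull-back to each grid line vanishes.

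On the image of each $\iota_i$, the form $\lambda_0$ differs from a smooth primitive of $\omega$ by a closed form with integer periods. So it comes from a vortex section. Transport this section to the images of the maps $f^l\circ\iota_i$, $l\leq n$, by the lift of $f$. By Lemma \ref{lem:tower} the result is bounded. Lemmas \ref{lem:exist} and \ref{lem:matching} give a bounded vortex section $\sigma$ over $\Sigma$ which agrees with it on these images, except within distance $C$ of their boundaries. Let $P$ be its set of poles.

The sections $f^*\sigma$ and $\sigma$ agree on the images with $l<n$, again except near the boundaries. Apply Lemma \ref{lem:matching} to them with $U=\Sigma$. We get $F$, $\chi$ and $b$ such that $f_0\coloneqq f\circ\chi$ satisfies
\begin{equation}\label{eq:invariant}
f_0^*\sigma=\sigma+b,\qquad f_0\circ e_p=e_{f_0(p)}\ \text{ near }0\text{ for all }p\in P .
\end{equation}
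Remove a margin of bounded width from each square, leaving a closed rectangle made of grid squares. Call its image $Q_i$, and call the sets $f^l(Q_i)$, $l<n$, the {\it floors}. With a wide enough margin, the supports of $F$ and $b$ are at any prescribed bounded distance from the floors.

The complement $B$ of the floors is open and connected. In the original units, $|B|\leq C/n$ for large $M$. Since each grid square contains one pole, $B$ contains exactly $|B|/a$ poles. Every orbit of $f_0$ meets $B$, so $P$ consists of at most $C/(an)$ orbits.

\smallskip
{\bf Step 2:} {\it Contraction.} Return to the original units, multiplying $b$ by $a$. The form $\lambda=a\,\sigma^*\alpha$ on $\Sigma\setminus P$ satisfies $f_0^*\lambda=\lambda+db$. Let $\Psi_r$ be the flow of the vector field $\xi$ with $\iota_\xi\omega=-\lambda$. Near a pole $\xi=(a-\rho)\partial_\rho$, so $\Psi_r$ is defined on $\Sigma\setminus P$ for all $r\geq0$. It satisfies $\Psi_r^*\lambda=e^{-r}\lambda$. It preserves $B$, because $\xi$ is tangent to the boundaries of the floors.

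The flow extends the charts $e_p$ to disjoint embeddings of $\BD(a)$ in which $\lambda=(\rho-a)\,d\theta$. The complement of the image of $\Psi_r$ consists of the disks $\{\rho\leq(1-e^{-r})a\}$. Define $f_r$ to be $\Psi_rf_0\Psi_r^{-1}$ on the image and $e_{f_0(p)}\circ e_p^{-1}$ on these disks. By \eqref{eq:invariant}, this is a smooth family of area-preserving diffeomorphisms, and
\[
f_r^*\lambda=\lambda+db_r,\qquad b_r\coloneqq e^{-r}\,b\circ\Psi_r^{-1},
\]
where $b_r$ is extended by zero. Put $\psi_r=f_0^{-1}f_r$. The path $\psi_r^{-1}$ has velocity field $\xi-f_r^*\xi$, so it is generated by the Hamiltonians $b_r$. They vanish on a fixed neighborhood of $P$. Let $F^r$ be the Hamiltonian vanishing there which generates $(\psi_{tr})_{t\in[0,1]}$, and set $H^r\coloneqq H\#F\#F^r$. Its return map is $f_r$.

The function $f_r^*\sigma-\sigma$ vanishes near $P$ and has differential $db_r/a$, so it equals $b_r/a$. Identify $Y_\phi$ with $Y_{f_r}$ by the flow of $H^r$, and identify the restrictions of $\ML$ to the fibres by parallel transport. Let $w(t)$ increase from $0$ to $1$ and be constant near the endpoints. Then $\sigma+w(t)b_r/a$ is a polarization of $H^r$, whose link is the suspension of $P$. Its form is $\lambda+d(wb_r)$, which takes the value $w'b_r=O(e^{-r})$ on $\partial_t$.

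To compute $\MR$, modify $\Psi_r$ radially in small disks around the poles, so that it becomes a diffeomorphism of $\Sigma$ equal to the identity near $P$. It still conjugates $f_0$ to $f_r$, and we use it to transport the angular form. The integrand of $\MR$ vanishes over the small disks and is multiplied by $e^{-r}$ elsewhere. So $\MR=O(e^{-r})$, and $(H^r)$ is a thin family.

\smallskip
{\bf Step 3:} {\it Decomposition into layers.} For an integer $r\geq1$ we have, also on the level of paths,
\[
f_r=f\circ\chi\circ\psi_1\circ(\Psi_1\psi_1\Psi_1^{-1})\circ\dots\circ(\Psi_{r-1}\psi_1\Psi_{r-1}^{-1}).
\]
In rescaled units, $F$ and $F^1$ are bounded and supported at distance at least $1$ from the floors, and $F^1$ is supported at distance at least $1/C$ from $P$. Apply Lemma \ref{lem:fragmentation} to both. The resulting layers form {\it stage $0$}. For $1\leq i<r$, the images under $\Psi_i$ of the layers of $F^1$ form {\it stage $i$}.

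Put $B_0=B$ and $B_i=\Psi_i(B\setminus P)$ for $i\geq1$. These are connected open sets of area $e^{-i}|B|$. Stage $i$ has at most $C$ layers and at most $C|B|/a$ disks. The disks lie in $B_i$ and have area at most $e^{-i}a$. Summing over the layers, Lemma \ref{lem:ruelle} gives
\begin{equation}\label{eq:ruellechange}
|\Ru(H^r,H)|\leq C|B| .
\end{equation}

\smallskip
{\bf Step 4:} {\it Packing.} Denote the layers by $F_j$, $j\geq1$, and put $\epsilon_j=e^{-i}a$ if $F_j$ belongs to stage $i$. Let $\epsilon=\sum\epsilon_j\leq Ca$. Divide $[0,1]$ into intervals $I_j$ of length $\epsilon_j/\epsilon$, in the order in which the layers act. Let $w_j(t)\geq0$ be a bump function in $I_j$ with integral $1$, and set
\[
F_*=\sum_jw_jF_j,\qquad G=\epsilon+\sum_j\epsilon_jw_j .
\]
Then $G>|F_*|$ and $\int_{I_j}G\,dt=2\epsilon_j$. Moreover, $H\#(F_*\pm G)$ is equivalent to $H^r\pm2\epsilon$.

Cut the region $\{0<s<F_*+G\}\subset\BR\times Y_f$ into the parts lying over the following sets, which cover $Y_f$ up to a null set. Except in (d), the parts are products of connected surfaces and Lemma \ref{lem:cost}(1) applies.
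\begin{itemize}
\item[(a)] The flow boxes $(0,n)\times\operatorname{int}Q_i$ through the floors. Each costs at most $2(2n\epsilon+|Q_i|)$. We have $\sum|Q_i|\leq A/n$, and the number of boxes does not depend on $M$. So the total is at most $C/n$ for large $M$.
\item[(b)] For a layer $F_j$ in stage $i$, the product of $I_j$ with the complement of its disks in $B_i$. This costs at most $2e^{-i}(2a+|B|)$.
\item[(c)] For each $i$, the products of the interval occupied by all stages with index greater than $i$ with the $|B|/a$ components of $B_i\setminus\overline{B_{i+1}}$. Each costs at most $Ce^{-i}a$.
\item[(d)] The sets $I_j\times\operatorname{int}U$, where $U$ is a disk of $F_j$. Cut again along $s=G-|U|w_j$. The lower part is a product of surfaces of areas at most $2\epsilon_j$. The upper part is $\langle1\pm F_0\rangle$, rescaled by $|U|\leq\epsilon_j$. By Lemma \ref{lem:cost}, the cost is at most $C\epsilon_j$.
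\end{itemize}
Summing the geometric series, we find that the total cost is at most $C/n$, uniformly in $r$. The region $\{F_*-G<s<0\}$ is treated in the same way, applying $(s,t)\mapsto(-s,-t)$ to each part. The shift by $2\epsilon$ changes $\Ru$ by an amount which tends to zero as $M\to\infty$. Lemma \ref{lem:loss} and \eqref{eq:ruellechange} now give the bounds on the loss.
\end{proof}

\section{A lower bound for thin families}\label{sec:lower}

\begin{prop}\label{prop:lower}
Let $(H_\pm^r)$ be thin families for the same $M\geq3$, whose links $P_\pm$ have $p$ components in total. Fix an integer $q\geq1$ and $\delta>0$. For all large $d$, every residue class modulo $qD$ contains an integer $k\geq d$ with
\[
\liminf_{r\to\infty}e_{d,k}(H_+^r,H_-^r)\geq-\frac{ap}{2}-\delta .
\]
\end{prop}

The proof occupies this section. We suppress $r$ from the notation and let $\varepsilon_r$ be the larger of the two defects. On $X=[0,1]\times Y_\phi$ put
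\begin{equation}\label{eq:Omega}
\Omega=\omega_\phi+d(H_s\,dt),
\end{equation}
where $H_s$ equals $H_-$ near $s=0$ and $H_+$ near $s=1$. Then $\frac12\int_X\Omega^2=\Vol(H_+,H_-)$.

\subsection{A symplectic surface}

Multiply the sections $\sigma_\pm$ by functions which equal $\sqrt\rho$ near $P_\pm$ and are positive elsewhere. We get sections over $\partial X$ of the line bundle associated to $\ML$, vanishing transversely along $P_\pm$. The zero set of a generic extension, suitably oriented, is a relative class $Z\in H_2(X,P_+,P_-)$ independent of $r$. By Stokes' theorem, every relative $2$-cycle $\Gamma$ whose boundary avoids the links satisfies
\begin{equation}\label{eq:stokes}
\int_\Gamma\Omega-\int_{\partial\Gamma}\lambda_\pm=a\,\Gamma\cdot Z .
\end{equation}

\begin{lem}\label{lem:surface}
There is a connected embedded surface $S\subset X$ such that:
\begin{enumerate}
\item near $\partial X$ it is the cylinder over $P_\pm$;
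\item it is a branched cover of the $(s,t)$-annulus, given near each branch point by $z^2=w$ in oriented complex coordinates $z$ on the fibre and $w$ on the base;
\item $[S]=Z+m[\Sigma]$ for some integer $m$;
\item the Euler number $N$ of its normal bundle, relative to the tube coordinates, is positive.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal B$ be the braid group of $\Sigma$ on $M$ strands. It is the fundamental group of the complement of an irreducible hypersurface in $\operatorname{Sym}^M\Sigma$, whose meridian is a positive half twist. So the kernel of $\mathcal B\to\pi_1(\operatorname{Sym}^M\Sigma)=H_1(\Sigma)$ is normally generated by this half twist.

The fibres of a simple branched cover $\Sigma\to S^2$ of degree $M$ express the identity of $\mathcal B$ as a non-empty product of conjugates of the half twist, whose permutations generate a transitive group. Hence the inverse of the half twist, and so every element of the kernel, is a product of such conjugates.

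The intersection of $Z$ with $\{t=0\}$ is a relative $1$-cycle in $[0,1]\times\Sigma$. Represent its class by a braid. This prescribes $S$ near $\{t=0\}\cup\partial X$. Cutting along $t=0$ gives a closed braid over the boundary of a square. Its class in $H_1(\Sigma)$ vanishes, since it is homologous to the boundary of the cut-open $Z$. A factorization into positive half twists extends it over the square, with one branch point for each factor. Property (3) holds because $H_2([0,1]^2\times\Sigma)=\BZ[\Sigma]$.

Finally, insert copies of the graph of the branched cover over small disks in the base. This makes $S$ connected. Each copy raises $m$ by $1$, and so raises the relative self-intersection number $N$ by $2M$.
\end{proof}

Fix $S$, independently of $r$, $d$ and $k$, and let $G$ be its genus. For large $L$, depending on $r$, the form $\Omega_L=\Omega+L\,ds\wedge dt$ is symplectic and positive on $S$. Indeed, $ds\wedge dt$ is positive on $S$ except at the branch points, where $S$ is tangent to a fibre and $\Omega$ is positive.

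Let $c_\tau$ be the Chern number on $S$ of the vertical tangent bundle, relative to the tube coordinates. The symplectic complement of this bundle is trivialized by $\partial_s$ on the base. Comparing with the splitting of $TX|_S$ into tangent and normal bundles gives the adjunction formula
\begin{equation}\label{eq:adjunction}
c_\tau=N+2-2G-p .
\end{equation}

\subsection{Concentrating the form near the surface}\label{subsec:concentrate}

Let $\beta$ be a connection form on the unit normal bundle of $S$ which equals $d\theta$ near $\partial S$ and whose curvature $-d\beta$ is a non-negative form on $S$. We choose it in \S\ref{subsec:RR}. By the symplectic neighborhood theorem, $S$ has a tubular neighborhood, extending the given tubes near $\partial X$, on which $\Omega_L=\Omega_L|_S+d(\rho\beta)$.

Take a small $\rho_1>0$. Let $h(\rho)$ be a smooth function with $h=\rho$ near $0$, $h'>0$ on $[0,\rho_1)$, and $h=a$ for $\rho\geq\rho_1$. Then
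\[
\eta\coloneqq d\big((h-a)\beta\big)=h'\,d\rho\wedge\beta+(a-h)(-d\beta)
\]
is a smooth closed form on $X$. It is $a$ times a Thom form of $S$, and $\int_X\eta^2=a^2N$.

On $\partial X$, the form $\Omega-\eta$ has the smooth primitives $\mu_\pm=\lambda_\pm-(h-a)\,d\theta$, which satisfy $|\mu_\pm(R_{H_\pm})|\leq\varepsilon_r$. Let $\nu$ be a $2$-form of integral $1$ supported in the interior of the $(s,t)$-annulus. By \eqref{eq:stokes} and Lemma \ref{lem:surface}(3), the pair $(\Omega-\eta+am\nu,\mu_\pm)$ vanishes on all relative cycles whose boundaries avoid the tubes. These represent all of $H_2(X,\partial X)$. Therefore
\begin{equation}\label{eq:decomposition}
\Omega=\eta-am\nu+d\mu
\end{equation}
for a $1$-form $\mu$ equal to $\mu_\pm$ near $\partial X$.

Integrate the square of \eqref{eq:decomposition}. The boundary terms are integrals of $\mu_\pm(R_{H_\pm})\,dt\wedge(\Omega+\eta)$. Next, insert \eqref{eq:decomposition} into Lemma \ref{lem:ruelle}(1), using an angular form which is standard in the tubes near $\partial X$. This time the boundary terms are the numbers $\MR$. We obtain
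\begin{equation}\label{eq:volru}
\Vol(H_+,H_-)=\tfrac12a^2N-amA+O(\varepsilon_r),\qquad\Ru(H_+,H_-)=ac_\tau-am(2-2g)+O(\varepsilon_r),
\end{equation}
with implied constants depending only on $A$.

Choose an $\Omega_L$-compatible $J$ on $X$ with the following two properties. On the support of $\eta$, it preserves the normal disks and the horizontal planes of $\beta$. Near $\partial X$, it is $s$-invariant, preserves the fibres $\Sigma$, and sends $\partial_s$ to $R_{H_\pm}$. These conditions are consistent in the tubes. The form $\eta$ is then non-negative on complex lines.

\begin{lem}\label{lem:curves}
Suppose that $E\coloneqq c_{d,k}(H_+,H_-)+amd+2d\varepsilon_r$ is finite. For any $k$ distinct points of $\operatorname{int}X$ and any $\epsilon>0$, there is a proper $J$-holomorphic curve $u$ in $\operatorname{int}X$, without constant components, which passes through these points and satisfies $\int_u\eta\leq E+\epsilon$.
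\end{lem}

\begin{proof}
Extend $\Omega$, $\eta$, $\mu$ and $J$ invariantly to $W=[-T,1+T]\times Y_\phi$. The map $(s,y)\mapsto(Ls+H_s(y),y)$ identifies $(W,\Omega_L)$ with the region between the graphs of $H_--LT$ and $H_++L(1+T)$. Choose non-degenerate Hamiltonians whose graphs lie just outside this region, and extend $J$ so that it is adapted to them everywhere beyond their graphs. Then every part of a $J$-curve has non-negative energy.

The definition of $c_{d,k}$, with continuity and the shift property, gives a curve of degree $d$ through the points whose part $u$ in $\operatorname{int}W$ satisfies
\[
\int_u\Omega_L\leq c_{d,k}(H_+,H_-)+dL(1+2T)+\epsilon/2 .
\]
As $\int_uds\wedge dt=d(1+2T)$, this says that $\int_u\Omega\leq c_{d,k}(H_+,H_-)+\epsilon/2$.

Let $\zeta(s)$ be a cutoff function supported in $(-T,1+T)$, equal to $1$ on $[0,1]$ and monotone on the two collars, with $|\zeta'|\leq C'\sqrt{1-\zeta}/T$. Here and below $C'$ is independent of $T$. In the collars, take $v=x\partial_s+yR_{H_\pm}+v'$ with $v'$ vertical. On the pair $(v,Jv)$ we have $ds\wedge dt=x^2+y^2$ and $\Omega=|v'|^2$, while
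\[
|ds\wedge\mu|\leq\varepsilon_r(x^2+y^2)+C'\sqrt{x^2+y^2}\,|v'| .
\]
So on complex lines in the collars,
\[
\zeta'\,ds\wedge\mu\leq(1-\zeta)\,\Omega+\big(\varepsilon_r|\zeta'|+C'T^{-2}\big)\,ds\wedge dt .
\]
Since $\int_ud(\zeta\mu)=0$, equation \eqref{eq:decomposition} yields
\[
\int_u\zeta\eta=\int_u\zeta\Omega+amd+\int_u\zeta'\,ds\wedge\mu\leq\int_u\Omega+amd+2d\varepsilon_r+2C'd/T .
\]
Take $T$ large and restrict $u$ to $\operatorname{int}X$.
\end{proof}

\subsection{The Riemann--Roch estimate}\label{subsec:RR}

Let $\hat S$ be a closed Riemann surface obtained by collapsing the boundary circles of $S$ to $p$ marked points. Let $\MN\to\hat S$ be a Hermitian holomorphic line bundle of degree $N$ with positive curvature, and let $\hat\beta$ be its connection form. Consider the ruled surface $V=\mathbb P(\MN\oplus\mathcal O)$, which contains $\hat S$ as the zero section. Let $V^\circ\subset V$ be the total space of $\MN$ over the complement of the marked points.

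\begin{lem}\label{lem:algebraic}
If $E$ is finite, then any $k$ distinct points of $V^\circ$ lie on an algebraic curve $\Gamma\subset V$ with $\Gamma\cdot\hat S\leq E/a$.
\end{lem}

\begin{proof}
For $0<a'<a$ put $\varrho=a'|v|^2/(1+|v|^2)$ on $\MN$. The form $\hat\eta=d((\varrho-a)\hat\beta)$ extends to a K\"ahler form on $V$. A fibre has area $a'$ and $\hat S$ has area $aN$. So $[\hat\eta]$ is dual to $a'[\hat S]$ plus $(a-a')N$ times the fibre class, and every curve $\Gamma$ has area at least $a'\,\Gamma\cdot\hat S$.

Let $\mathcal K\subset V^\circ$ be a compact neighborhood of the given points. Choose a smooth map $S\to\hat S$ with non-negative Jacobian which collapses a neighborhood of $\partial S$ to the marked points and is a diffeomorphism over a neighborhood of the projection of $\mathcal K$. The pull-back of $\MN$ is trivialized near $\partial S$ and has relative Euler number $N$. So we can identify it with the normal bundle of $S$ and take $\beta$ to be the pull-back of $\hat\beta$.

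The radial map defined by $h(\rho)=\varrho$ embeds $\mathcal K$ in $\operatorname{int}X$ and pulls $\eta$ back to $\hat\eta$. The complex structure of $\MN$ preserves the fibres and the horizontal planes. Hence we can choose $J$ in \S\ref{subsec:concentrate} so that this embedding is holomorphic. Lemma \ref{lem:curves} gives a closed analytic curve in $\operatorname{int}\mathcal K$ through the points, of area at most $E+\epsilon$.

The number $E$ does not depend on these choices. Let $\mathcal K$ exhaust $V^\circ$ and let $\epsilon\to0$. We use two theorems of Bishop \cite{Bis64}. First, a limit of analytic curves of bounded area is an analytic curve. Second, an analytic curve of finite area in the complement of a subvariety has analytic closure. We obtain an algebraic curve $\Gamma\subset V$ through the points with $a'\,\Gamma\cdot\hat S\leq E$. Since $\Gamma\cdot\hat S$ is an integer, the lemma follows by taking $a'$ close to $a$.
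\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
We may assume that $E$ is finite. Put $n=\lfloor E/a\rfloor\geq0$. After adding fibres, the curves of Lemma \ref{lem:algebraic} satisfy $\Gamma\cdot\hat S=n$. Inside $\MN$, such a curve is the zero set of a non-zero polynomial $\sum_{i\geq0}s_iv^i$, where $s_i\in H^0(\hat S,\MM\otimes\MN^{-i})$ and $\MM$ is a line bundle of degree $n$. The bundles $\MM$ form a family of dimension $G$. Since these curves pass through all $k$-tuples of distinct points, counting dimensions gives
\[
k\leq G+\max_\MM\sum_{i\geq0}h^0(\MM\otimes\MN^{-i}).
\]
By the Riemann--Roch theorem, the $i$-th term equals $n-iN+1-G$ if $n-iN>2G-2$. It vanishes if $n-iN<0$, and the remaining terms have bounded sum. Therefore
\[
k\leq\sum_{0\leq i\leq n/N}(n-iN+1-G)+O(1)=\frac1{2N}\Big(n+\frac{N+2-2G}2\Big)^2+O(1),
\]
where $O(1)$ depends only on $N$ and $G$. With \eqref{eq:adjunction}, this gives
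\[
c_{d,k}(H_+,H_-)+amd+2d\varepsilon_r\geq a\sqrt{2Nk}-\frac a2(c_\tau+p)-o(1)\qquad(k\to\infty),
\]
uniformly in $d$ and $r$. Insert this and \eqref{eq:volru} into the definition of $e_{d,k}$. The terms containing $c_\tau$ cancel. So do those containing $m$, because $D-d=1-g$. What remains is
\[
\liminf_{r\to\infty}e_{d,k}(H_+^r,H_-^r)\geq-\frac{ap}2-\frac AD\big(\sqrt k-\sqrt{k_0}\big)^2-o(1),\qquad k_0\coloneqq\frac{a^2ND^2}{2A^2}.
\]
Choose $k$ in the given residue class with $|k-k_0|\leq qD$. The middle term is then $O(1/D)$, and $k\geq d$ for large $d$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

All the results follow from one inequality, which needs no finiteness assumption.

\begin{theorem}\label{thm:lower}
Fix $H_\pm\in C^\infty(Y_\phi)$, an integer $q\geq1$ and $\delta>0$. For all large $d$, every residue class modulo $qD$ contains an integer $k\geq d$ with
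\[
e_{d,k}(H_+,H_-)\geq-\tfrac12\big(\Pi(\phi_{H_+})+\Pi(\phi_{H_-})\big)-\delta .
\]
\end{theorem}

\begin{proof}
The constant $K$ in Proposition \ref{prop:reduction} does not depend on the accuracy. So Propositions \ref{prop:reduction} and \ref{prop:thin} give a constant $C$ such that, for every $n$, there are thin families $(H_\pm^r)$ with a common $M$ satisfying $ap\leq C/n$ and
\[
\ell(H_+,H_+^r)+\ell(H_-^r,H_-)\leq\tfrac12\big(\Pi(\phi_{H_+})+\Pi(\phi_{H_-})\big)+C/n
\]
for all integers $r\geq1$. Fix $n>4C/\delta$ and let $d$ be large. By Proposition \ref{prop:lower}, there is an integer $r$ such that each of the finitely many residue classes contains some $k'\geq d$ with $e_{d,k'}(H_+^r,H_-^r)\geq-\delta/4$.

Choose $k_\pm$ such that $e_{d,k_+}(H_+,H_+^r)$ and $e_{d,k_-}(H_-^r,H_-)$ are each at least $-\ell-\delta/4$, where $\ell$ is the corresponding loss. Then choose $k'$ so that $k=k_++k'+k_-$ lies in the given class, and use superadditivity.
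\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The quantity to be estimated is $e_d\coloneqq\sup_ke_{d,kD}$. Theorem \ref{thm:lower} bounds it from below. By \eqref{eq:antisym} we have $e_d(H_+,H_-)\leq-e_d(H_-,H_+)$, so the same theorem for the reversed pair bounds it from above.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Theorem \ref{thm:main} gives $\liminf e_d(H,0)\geq-A/2$. For the other inequality, we use the estimate $c_{d,jD+d}(0,0)\leq jA+Bd$ for $j\geq0$ from the proof of \cite[Theorem 2.17]{Edt22}. There $B$ is the area of an auxiliary sphere, and any $B>0$ is allowed when $\phi=\id$. Hence $e_{d,jD+d}(0,0)\leq-Ad/D$.

By Theorem \ref{thm:lower}, there is $k\geq d$ with $k\equiv d\pmod D$ and $e_{d,k}(0,H)\geq-A/2-o(1)$. Superadditivity gives $e_{d,k}(0,H)+e_{d,jD}(H,0)\leq-Ad/D$ for all $j\geq0$. So $e_d(H,0)\leq-A/2+o(1)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pfh}]
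If $\sigma$ is $U$-cyclic of order $m$, then $c_{d,k}-kA/D\leq\Delta_\sigma$ whenever $mD$ divides $k$ \cite[\S1.5]{Edt22}. Apply Theorem \ref{thm:lower} with $q=m$ to both orderings of the pair, and use that $\Delta_\sigma$ is antisymmetric.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:link}]
On the sphere, all non-zero PFH classes are $U$-cyclic of order $1$ \cite{EH21}. Chen \cite[Theorem 1]{Che22} compares the PFH spectral invariant of the unit $\mathfrak e$ with the spectral invariant $c_{\underline L}$ of a suitable monotone link with $d$ components. In the normalization of \cite{CHMSS21}, his result gives $|d\,c_{\underline L}(H)-\Delta_{\mathfrak e}(H,0)|\leq1$. Since $\Pi\leq1$, Corollary \ref{cor:pfh} implies
\[
\limsup_{d\to\infty}\Big(d\,c_{\underline L}(H)-(d+1)\Vol(H,0)+\tfrac12\Ru(H,0)\Big)\leq2
\]
for every $H$. For $n\in\BZ$ let $H^{(n)}(t,x)=nH(nt,x)$. Passing from $H$ to $H^{(n)}$ multiplies $\mu_d$ and $\Vol(\cdot,0)$ by $n$. It also multiplies $\Ru(\cdot,0)$ by $n$, as one sees with an angular form pulled back from $S^2$. Subadditivity of $c_{\underline L}$ gives $\mu_d\leq c_{\underline L}$ \cite{CHMSS21}. So
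\[
\limsup_{d\to\infty}\ n\Big(d\,\mu_d(H)-(d+1)\Vol(H,0)+\tfrac12\Ru(H,0)\Big)\leq2
\]
for every $n\in\BZ$. Let $n\to\pm\infty$.
\end{proof}

\appendix

\section{Properties of the relative Ruelle invariant}

\begin{lem}\label{lem:ruelle}
\begin{enumerate}
\item Let $\Omega$ be as in \eqref{eq:Omega}. For every angular form over $X=[0,1]\times Y_\phi$,
\[
\Ru(H_+,H_-)=\int_X\kappa\wedge\Omega+\int_{Y_\phi}(\rot_{H_+}-\rot_{H_-})\,dt\wedge\omega_\phi,
\]
where $\rot_{H_\pm}$ are computed on the two boundary components. In particular, $\Ru$ does not depend on the angular form.
\item $\Ru$ is $C^\infty$ continuous, $\Ru(H_1,H_3)=\Ru(H_1,H_2)+\Ru(H_2,H_3)$, and $\Ru(H+c,H)=(2-2g)c$ for constants $c$.
\item $\Ru$ vanishes on pairs of equivalent Hamiltonians.
\item If $F$ is a sum of radial functions $F_i(\rho)$ supported in the interiors of disjoint closed Darboux disks $U_i$, then $|\Ru(H\#F,H)|\leq\sum(3+\max|F_i'|)\,|U_i|$.
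\end{enumerate}
\end{lem}

\begin{proof}
(1) Two angular forms differ by an exact form plus a $1$-form $\xi$ from the base; to see this, subtract the differential of a fibrewise primitive of their difference. The exact form has no effect. The form $\xi$ replaces $\kappa$ by $\kappa-d\xi$, which changes the first integral by $-\int_{\partial X}\xi\wedge\Omega$. By the ergodic theorem, it changes the second integral by $\int_{\partial X}\xi\wedge\Omega$. For a form pulled back from $Y_\phi$, the formula is the definition.

(2) Use a Hermitian connection. The angles swept out by two rays along the same trajectory differ by less than $1$. So $\int\rot_H$ is within $A/T$ of the integral of the mean angular velocity over time $T$, and the latter is continuous in $H$. The two identities follow from the definition.

(3) Take the path $H_s$ with constant return map $f$, and use the flows to identify $X$ with $[0,1]\times Y_f$. Then $\Omega=\omega_f+ds\wedge\zeta_s$, where the $\zeta_s$ are closed $1$-forms vanishing on the fibre $t=0$. So $[\zeta_s]=c(s)[dt]$, and $A\int c(s)\,ds=\Vol=0$. Apply (1) with an angular form pulled back from $Y_f$. The rotation terms cancel, and the first integral is $(2-2g)\int c(s)\,ds=0$.

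(4) Work in $Y_{\phi_H}$, with $F$ supported in the box $[0,\frac12]\times U$, where $U=\bigcup U_i$. Use a Hermitian connection which is the standard flat one in the box. Then $\int F\,dt\wedge\kappa=0$. The two flows have the same orbits avoiding the box, and the same excursions between consecutive visits to it.

For $x\in U$, let $w(x)$ be the angle swept out by a measurably chosen ray during the excursion starting at $(\frac12,x)$. It is integrable by Kac's lemma. For either flow, the integral of $\rot$ over the orbits meeting the box is the integral over $U$ of the mean angle per return. The excursions contribute $\int_Uw\,\omega$, up to an error of at most $|U|$ for each flow. A passage through the box over $U_i$ contributes $0$ for $H$, and at most $1+\max|F_i'|$ in absolute value for $H\#F$.
\end{proof}

\section{Bounded fragmentation}\label{sec:fragmentation}

Let $\mathcal G$ be the group of compactly supported area-preserving diffeomorphisms of $\BD(1)$. It is contractible, and the integral of a compactly supported generating Hamiltonian is the Calabi homomorphism. Let $\mathcal T\subset\mathcal G$ consist of the identity and the time-one maps of twists. Let $\mathcal G_0$ be the subgroup of elements supported in the closure of $\BD(\frac12)$. With the $C^\infty$ topology, $\mathcal G_0$ is a Polish group.

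\begin{lem}\label{lem:baire}
The set $\mathcal T$ generates $\mathcal G$, and the word length is locally bounded on $\mathcal G_0$.
\end{lem}

\begin{proof}
The set $\mathcal T$ is symmetric and invariant under conjugation, so it generates a normal subgroup. This subgroup contains a non-trivial element with Calabi invariant zero, namely the product of opposite twists on disjoint disks of equal area. The kernel of the Calabi homomorphism is simple \cite{Ban78}, so the subgroup contains it. Twists realize all small Calabi invariants, so the subgroup is $\mathcal G$.

The sets $\mathcal T^n\cap\mathcal G_0$ are analytic, and hence have the Baire property. They cover $\mathcal G_0$, so one of them is not meagre. By Pettis' theorem \cite[Theorem 9.9]{Kec95}, $\mathcal T^{2n}$ then contains a neighborhood of the identity in $\mathcal G_0$. Translating this neighborhood proves the lemma.
\end{proof}

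\begin{proof}[Proof of Lemma \ref{lem:fragmentation}]
Choose nearly round Darboux disks in $O$, of a small area $u\leq1$ depending only on $K$, such that the concentric disks of area $u/8$ cover the support of $F$. We can do this so that the disks fall into a bounded number of families, each consisting of disjoint disks. Each family has at most $|O|/u$ members. Choose bounded functions $\beta_l$, supported in the concentric disks of area $u/4$ of the $l$-th family, whose sum is $1$ on the support of $F$.

Put $G_l=(\beta_1+\dots+\beta_l)F$ and $G_0=0$. The flow of $F$ is the product of the paths $(\phi_{G_{l-1}}^t)^{-1}\phi_{G_l}^t$, which are generated by $(\beta_lF)\circ\phi_{G_{l-1}}^t$. After first dividing time into a bounded number of short intervals, we may assume that these paths are supported in the concentric disks of area $u/2$.

In each disk we get an element of $\mathcal G_0$ which, for every $j$, satisfies a $C^j$ bound depending only on $K$ and $j$ once $M$ is large. These bounds define a compact subset of $\mathcal G_0$. By the Arzel\`a--Ascoli theorem, our elements lie in any given neighborhood of it for large $M$. By Lemma \ref{lem:baire}, each is therefore a product of a bounded number of twists. Since $\mathcal G$ is contractible, this factorization holds up to homotopy of paths, and the integral of the Hamiltonian is constant along the homotopy. Combining the twists from the disjoint disks of one family gives the layers.
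\end{proof}

\end{document}
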